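# Multiple points of arbitrary Lévy processes, and Kesten's theorem with several time parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Lévy processes in $\mathbb R^d$ have $k$-multiple points, with no assumption on the process. We find the Hausdorff and packing dimensions of the multiple points and multiple times. The main step extends the Kesten–Bretagnolle theorem on hitting points to every additive Lévy process. This also decides when arbitrary independent Lévy processes intersect.

## 1. Introduction

### Previous results

Kesten [Ke] and Bretagnolle [Br] determined which points an arbitrary Lévy process hits. The hard case is that of a singular potential measure, where a range of Lebesgue measure zero might still contain some fixed point with positive probability.

The general criteria for multiple points and intersections all exclude this case.

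* Following Evans [Ev], Le Gall, Rosen and Shieh [LRS] showed that $k$-multiple points exist if there is a potential density $u\in L^k_{\rm loc}$ with $u(0)>0$. Fitzsimmons and Salisbury [FS] completed the proof of this criterion, conjectured by Hendricks and Taylor, for processes with a potential density.
* Khoshnevisan, Xiao and Zhong [KXZ], Khoshnevisan and Xiao [KX] and Yang [Y1] determined when the range of an additive Lévy process has positive Lebesgue measure.
* Assuming densities and positivity conditions, [KSX, KX, Y1, Y2] give intersection criteria and the Hausdorff dimensions of intersections, multiple points and level sets. In particular, [KX, Y1] settle Bertoin's intersection problem for two subordinators [Be2] when one of them has a suitably positive potential density.
* Luks and Xiao [LX1, LX2] evaluated the Hausdorff dimension for symmetric operator stable and semistable processes. In [LX2] they ask for the non-symmetric case, the packing dimension and the exact Hausdorff measure.

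We remove all density, positivity and symmetry hypotheses, and we obtain packing dimensions as well. This answers the first two questions of Luks and Xiao. We do not treat the third.

### Setting

Let $X_1,\dots,X_N$ be independent càdlàg Lévy processes in $\mathbb R^d$, started at $0$, with $\mathbb Ee^{i\xi\cdot X_j(t)}=e^{-t\Psi_j(\xi)}$. The associated *additive Lévy process*, its *kernel* and its *potential measure* are
$$Z(t)=\sum_jX_j(t_j),\qquad K(\xi)=\prod_j\operatorname{Re}\frac1{1+\Psi_j(\xi)},\qquad U=\int_{\mathbb R_+^N}e^{-|t|_1}\,\mathbb P(Z(t)\in\cdot)\,dt .$$
Write $\mathbb T=(0,\infty)^N$, and let $\mathbb B_r$ be the closed ball of radius $r$ about $0$.

The functions $|\Psi_j|^{1/2}$ are subadditive [BF, §7]. Hence
$$W=\{\xi:\text{ every }\Psi_j\text{ is bounded on }\mathbb R\xi\}$$
is a linear subspace. We call $V=W^\perp$ the **active subspace**.

A Lévy process with bounded exponent is compound Poisson, possibly zero [Be1, Ch. I]. Applying this to the projection on $W$, we see that the jumps of $X_j$ lying outside $V$ sum to a compound Poisson process $C_j$. The remainder $Y_j=X_j-C_j$ is a Lévy process in $V$, independent of $C_j$. Thus
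$$Z=Y+C,$$
and $Y$ has active subspace $V$. Let $\Sigma\subset V$ be the support of the potential measure of $Y$, and let $\Sigma^\circ$ be its interior in $V$.

Unless some nonzero linear functional makes all the $X_j$ compound Poisson, we have $V=\mathbb R^d$ and $C=0$. Lebesgue measure on $\{0\}$ means the unit mass.

### Results

For a single Lévy process $X$ and $k\ge2$, put $U^q=\int_0^\infty e^{-qt}\,\mathbb P(X(t)\in\cdot)\,dt$ and
$$\mathcal T_k=\{0<t_1<\dots<t_k: X(t_1)=\dots=X(t_k)\},\qquad M_k=\{X(t_k):t\in\mathcal T_k\}.$$
Allowing $t_1=0$ adds at most one point to $M_k$. By the Markov property at time $1$, it does not change the following criterion.

**Theorem 1.** *Let $X$ be any Lévy process in $\mathbb R^d$, with active subspace $V$. The following are equivalent.*

1. *$M_k\neq\emptyset$ with positive probability.*
2. *$M_k\ne\emptyset$ almost surely.*
3. *The restriction of $U^1$ to $V$ has a density $u$ with respect to Lebesgue measure on $V$, with $u>0$ a.e. and $u\in L^k(V)$.*

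*In that case, almost surely,*
$$\dim_HM_k=\liminf_{r\to0}\frac{\log\int_{V\cap \mathbb B_r}u^k}{\log r},\qquad \dim_PM_k=\limsup_{r\to0}\frac{\log\int_{V\cap \mathbb B_r}u^k}{\log r}.$$
*Moreover, $\dim_H\mathcal T_k$ and $\dim_P\mathcal T_k$ are a.s. the lower and upper limits of $-\log\int_V(u^q)^k/\log q$ as $q\to\infty$, where $u^q$ is the density of $U^q|_V$.*

So absolute continuity is a consequence of having double points. For example, take the symmetric process on $\mathbb R$ with no Gaussian part and Lévy measure $\sum_na_n^{-\alpha}(\delta_{a_n}+\delta_{-a_n})$, where $a_n=2^{-n!}$ and $0<\alpha<2$. Then $\Psi(2\pi/a_n)\to0$, so $U^1$ has no density. The path is therefore a.s. injective, however close $\alpha$ is to $2$.

**Theorem 2.** *For every additive Lévy process and every $x\in\mathbb R^d$,*
$$\mathbb P(x\in Z(\mathbb T))>0\iff\int_VK(\xi)\,d\xi<\infty\ \text{ and }\ \mathbb P\big(x-C(1,\dots,1)\in\Sigma^\circ\big)>0 .$$
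*If the integral is finite, then $\Sigma^\circ\ne\emptyset$.*

When $V=\mathbb R^d$, either the integral diverges and no point is hit, or the points that are hit form exactly the interior of $\operatorname{supp}U$. The proof does not use the one-parameter theorem.

**Theorem 3.** *Let $(Z,H)$ be any additive Lévy process in $\mathbb R^d\times\mathbb R^n$, with kernel $K(\xi,\eta)$. Let $V$ be the active subspace of $Z$, and suppose $\int_VK(\xi,0)\,d\xi<\infty$. Put*
$$\Gamma_x=\{H(t):t\in\mathbb T,\ Z(t)=x\},\qquad\kappa(r)=r^n\int_{V\times\mathbb R^n}e^{-r^2|\eta|^2}K(\xi,\eta)\,d\xi\,d\eta .$$
*Then for every $x$, almost surely on $\{\Gamma_x\ne\emptyset\}$,*
$$\dim_H\Gamma_x=\underline\beta:=\liminf_{r\to0}\frac{\log\kappa(r)}{\log r},\qquad\dim_P\Gamma_x=\overline\beta:=\limsup_{r\to0}\frac{\log\kappa(r)}{\log r}.$$
*For the level sets of $Z$, that is for $H(t)=t$, one has $\kappa(1/q)\asymp J(q)$ for $q\geq1$, where*
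$$J(q)=\int_V\prod_j\operatorname{Re}\frac1{q+\Psi_j(\xi)}\,d\xi$$
*and the $\Psi_j$ are the exponents of $Z$.*

The integrability assumption loses nothing: without it, $\Gamma_x$ is a.s. empty by Theorem 2.

**Intersections.** For arbitrary independent Lévy processes $X_1,\dots,X_k$, take
$$Z(t)=\big(X_j(t_j)-X_k(t_k)\big)_{j<k},\qquad H(t)=X_k(t_k).\tag{1}$$
Then $\Gamma_0=\bigcap_jX_j((0,\infty))$. Theorem 2 decides whether this set can be nonempty, and Theorem 3 gives both of its dimensions.

For two subordinators that are not compound Poisson, $\Sigma$ is a closed semigroup containing arbitrarily small numbers of both signs, so $\Sigma=\mathbb R$. This solves Bertoin's problem without a density assumption.

**Corollary 4.** *Let $X_1,X_2$ be independent subordinators, neither compound Poisson. Their ranges meet in $(0,\infty)$ with positive probability if and only if*
$$\int_{\mathbb R}\operatorname{Re}\frac1{1+\Psi_1(\xi)}\,\operatorname{Re}\frac1{1+\Psi_2(\xi)}\,d\xi<\infty.$$

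**Corollary 5.** *Let $X$ be a full Lévy process in $\mathbb R^d$ with $X(ct)\overset d=c^BX(t)$ for some $c>1$ and some matrix $B$. Symmetry is not assumed. Let $1/\alpha_1,\dots,1/\alpha_d$ be the real parts of the eigenvalues of $B$, and put $\theta=k-(k-1)\operatorname{tr}B$. Then $X$ has $k$-multiple points if and only if $\theta>0$ and $\operatorname{supp}U^1=\mathbb R^d$. In that case, a.s.,*
$$\dim_HM_k=\dim_PM_k=\min_{y\ge0}\Big\{\theta y+\sum_{i=1}^d(1-y/\alpha_i)_+\Big\}.$$

For symmetric $X$ the support condition is automatic, and we recover the dimension formulas of [LX1, LX2]. Those papers also assert that multiple points exist at $\theta=0$ when $B$ is a single Jordan block ([LX1], $d=3$, Case (d); [LX2], Theorem 2, Case (A.2)). Corollary 5 corrects this. For $k=2$ there is a direct check: scaling gives $|\{\Psi\le t\}|\asymp t^{\operatorname{tr}B}$, so their test integral $\int(1+\Psi)^{-2}$ diverges when $\operatorname{tr}B=2$.

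**Method.** If a point is hit, then a fixed proportion of every Gaussian truncation of $\int K$ comes from one sublevel set of the exponents. This forces a sublevel set to be an approximate subgroup of $\mathbb R^d$. Such a set lies at bounded distance from a subspace, and that subspace must be contained in $W$.

## 2. Preliminaries

Hitting events are projections of Borel sets, hence universally measurable. Exceptional sets are enlarged to Borel null sets before Fubini's theorem is applied. We write $p_\varepsilon$ for the Gaussian density with Fourier transform $\gamma_\varepsilon(\xi)=e^{-\varepsilon^2|\xi|^2}$, in any dimension.

Since $\operatorname{Re}(q+\Psi)^{-1}=(q+\operatorname{Re}\Psi)/|q+\Psi|^2$, removing a compound Poisson part changes this quantity by a bounded factor, uniformly in $q\ge1$. A linear time change does the same.

We use the standard **shift property**. If $\tau\in\mathbb R_+^N$ is independent of $Z$, then $Z(\tau+\cdot)-Z(\tau)$ is a copy of $Z$ on $\mathbb R_+^N$, independent of $(\tau,Z(\tau))$.

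If $\tau$ has a positive density, the law of $Z(\tau)$ is equivalent to $U$. In particular, all convolution powers of $U$ are equivalent to $U$. So $\operatorname{supp}U$ is a closed semigroup. By right continuity it contains $0$ and, a.s., the whole range. We call $\tau$ *exponential* if it has density $e^{-|t|_1}$ and is independent of $Z$.

Extend each $X_j$ to times in $\mathbb R$, with stationary independent increments. The probability measure
$$R=2^{-N}\int_{\mathbb R^N}e^{-|t|_1}\,\mathbb P(Z(t)\in\cdot)\,dt$$
is symmetric, and $\widehat R=K$. Give $\mathbb R^d\times\Omega$ the measure $dx\otimes\mathbb P$, where $\Omega$ is the product path space. For $F\ge0$ define
$$E_tF(x,\omega)=\int F\big(x+Z(t,\omega)-Z(t,\omega'),\,\omega'\big)\,\mathbb P(d\omega').$$
This resamples the paths while keeping the position $x+Z(t)$ fixed.

Part (a) of the next lemma, and Lemma 7, follow the method of [KXZ, KX], which rests on Cairoli's iteration of Doob's inequality.

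**Lemma 6.** *Let $T\in\mathbb N$, and let $t$ range over the rational points of $[0,T]^N$.*

*(a) $\|\sup_tE_tF\|_2\le4^N\|F\|_2$.*

*(b) If $F\geq0$ is bounded, then $\inf_tE_tF>0$ a.e. on $\{F>0\}$.*

*Proof.* Fix $j$ and $s$. The position $x+X_j(s)$, the increments of $X_j$ before $s$, its increments after $s$, and the other paths together determine $(x,\omega)$. Their joint distribution is a product measure whose first factor is Lebesgue measure.

Let $\mathcal P^j_s$ be generated by $(x+X_j(v))_{v\le s}$ and the other paths. Define $\mathcal F_s^j$ in the same way with $v\ge s$. Conditioning on $\mathcal F^j_s$ and then on $\mathcal P^j_s$ resamples $X_j$ and keeps $x+X_j(s)$ fixed. So $E_t$ is a composition of $2N$ conditional expectations, each taken from a monotone family of $\sigma$-fields indexed by one coordinate of $t$.

For each family, the space splits into countably many sets of finite measure belonging to its smallest $\sigma$-field. The usual martingale inequalities therefore apply. By positivity, $\sup_tE_tF$ is at most the composition of the $2N$ maximal operators applied to $F$. Doob's inequality gives (a).

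Likewise, $\inf_tE_tF$ is at least the composition of the $2N$ operators $G\mapsto\inf_s\mathbb E[G\mid\mathcal G_s]$ applied to $F$. Let $A$ be one of the sets of finite measure above. Stopping when the martingale first falls below $b$, along finite sets of indices, gives
$$\int_{A\cap\{\inf_s\mathbb E[G|\mathcal G_s]<b\}}G\le b\,(dx\otimes\mathbb P)(A).$$
Letting $b\to0$ shows that the infimum is positive a.e. on $\{G>0\}$. Applying this $2N$ times gives (b). ∎

Let $\mathcal R_T$ be the closure of $Z([0,T]^N)$.

**Lemma 7.** *For every symmetric positive definite matrix $A$,*
$$\mathbb E\,|\mathcal R_T+A\mathbb B_1|\lesssim\Big(\int e^{-|A\xi|^2}K(\xi)\,d\xi\Big)^{-1},$$
*with a constant depending only on $T$, $N$ and the dimension.*

*Proof.* Let $f$ be the Gaussian density with $\widehat f(\xi)=e^{-|A\xi|^2}$, and put $I=R*f(0)=(2\pi)^{-d}\int\widehat fK$. For $y\in A\mathbb B_1$ we have $f(z+y)+f(z-y)\ge2e^{-1/4}f(z)$. Since $R$ is symmetric, it follows that $R*f\ge e^{-1/4}I$ on $A\mathbb B_1$.

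Put $F(x,\omega)=2^{-N}\int_{\mathbb R^N}e^{-|s|_1}f(x+Z(s))\,ds$. Stationarity of increments gives
$$E_tF\ge e^{-|t|_1}\,R*f(x+Z(t)).$$
By right continuity, $\sup_tE_tF\ge e^{-NT-1/4}I$ whenever $-x\in\mathcal R_T+A\mathbb B_1$. On the other hand,
$$\|F\|_2^2=4^{-N}\int_{\mathbb R^N}\prod_j(1+|h_j|)e^{-|h_j|}\;\mathbb E(f*f)(Z(h))\,dh\lesssim\int_{\mathbb R^N} e^{-|h|_1/2}\,\mathbb E(f*f)(Z(h))\,dh.$$
The last integral is a constant times $\int\widehat f^{\,2}\prod_j\operatorname{Re}(\frac12+\Psi_j)^{-1}$, which is $\lesssim I$. Lemma 6(a) and Chebyshev's inequality give the bound $I/I^2$. ∎

The next lemma is Schreiber's theorem [Sc]; see also [Fi]. We include a proof.

**Lemma 8.** *Let $A=-A\subset\mathbb R^d$ be nonempty, with $A+A\subset A+\mathbb B_b$ for some $b$. Then $A$ is at finite Hausdorff distance from a linear subspace.*

*Proof.* Let $D$ be the closed convex hull of $A$, and let $E$ be the largest subspace contained in $D$. Then $D=E+(D\cap E^\perp)$. The second summand is closed, convex and symmetric and contains no line, so it is bounded.

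We may therefore replace $A$ by its projection on $E$. It remains to show that $\operatorname{dist}(w,A)$ is bounded for $w\in E$.

Every nonzero linear functional on $E$ is unbounded above on $A$. By compactness there is a finite set $A_0\subset A$ such that each unit vector $e\in E$ satisfies $e\cdot a_0>b+1$ for some $a_0\in A_0$. Let $m=\max_{A_0}|a_0|^2$.

Suppose $a\in A$ and $v=w-a$ has $|v|\ge m$. Choose $a_0$ for $e=v/|v|$. Then
$$|v-a_0|\le|v|-e\cdot a_0+\frac{|a_0|^2}{2|v|}\le|v|-b-\tfrac12 .$$
Some $a'\in A$ lies within $b$ of $a+a_0$, and then $|w-a'|\le|w-a|-\frac12$. Iterating gives $\operatorname{dist}(w,A)\le m$. ∎

## 3. Proof of Theorem 2

Let $\mathcal R^*$ be the union of the closures of $Z([\delta,T]^N)$ over $0<\delta<T$. We prove that the criterion holds both for $Z(\mathbb T)$ and for this larger set.

**Proposition 9.** *If $V=\mathbb R^d$ and $\mathbb P(x\in\mathcal R^*)>0$ for some $x$, then $\int K<\infty$.*

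*Proof.* **Step 1: a Fourier inequality.** Put $\Lambda=\prod_j|1+\Psi_j|$, so that $K\ge\Lambda^{-2}$. Choose $\delta>0$ and $T\in\mathbb N$ such that $x$ lies in the closure of $Z([\delta,T]^N)$ with positive probability.

Let $\tau$ be the sum of three independent exponential vectors, and let $\mu$ be the law of $Z(\tau)$. Then $|\widehat\mu|=\Lambda^{-3}$. Since $\tau\in(0,\delta)^N$ with positive probability, the shift property gives
$$\mathbb E\,\mu(x-\mathcal R_T)>0 .$$
For every compact set $F$, uniformly in $\varepsilon$,
$$\mu(F)\lesssim\int_{F+\mathbb B_\varepsilon}\mu*p_\varepsilon\lesssim|F+\mathbb B_\varepsilon|\int\gamma_\varepsilon\Lambda^{-3}.$$
Take $F=x-\mathcal R_T$ and apply Lemma 7. We obtain a constant $M$ such that, for all $\varepsilon>0$,
$$\int\gamma_\varepsilon K\le M\int\gamma_\varepsilon\Lambda^{-3}.$$
On $\{\Lambda>2M\}$ we have $M\Lambda^{-3}\le K/2$, so that part of the right side can be absorbed into the left.

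Put $\psi=\sum_j|\Psi_j|^{1/2}$ and $A_r=\{\psi\le r\}$. The function $\psi$ is continuous, even and subadditive. Choose $a>0$ with $\{\Lambda\le2M\}\subset A_a$. Since $\Lambda\geq1$,
$$\int\gamma_\varepsilon K\le2M\int_{A_a}\gamma_\varepsilon\qquad\text{for all }\varepsilon>0.\tag{2}$$
It now suffices to show that $A_a$ is bounded.

**Step 2: an approximate subgroup.** The kernel $K\geq\Lambda^{-2}$ is bounded below on $A_{5a}$. So (2) gives
$$\int_{A_{5a}}\gamma_\varepsilon\le M'\int_{A_a}\gamma_\varepsilon,$$
with $M'$ independent of $\varepsilon$.

Suppose $\xi_1,\dots,\xi_m\in A_{4a}$ satisfy $\psi(\xi_i-\xi_l)>2a$ for $i\ne l$. The sets $\xi_i+A_a$ are then disjoint subsets of $A_{5a}$. Since $A_a$ is symmetric,
$$\int_{\xi_i+A_a}\gamma_\varepsilon=\gamma_\varepsilon(\xi_i)\int_{A_a}\gamma_\varepsilon(\xi)\cosh(2\varepsilon^2\xi\cdot\xi_i)\,d\xi\ge\gamma_\varepsilon(\xi_i)\int_{A_a}\gamma_\varepsilon .$$
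The last integral is positive because $A_a$ is a neighbourhood of $0$. Hence $\sum_i\gamma_\varepsilon(\xi_i)\le M'$, and letting $\varepsilon\to0$ gives $m\le M'$.

Take a maximal such family. Then
$$A_{2a}+A_{2a}\subset A_{4a}\subset A_{2a}+\{\xi_1,\dots,\xi_m\}.$$
By Lemma 8, $A_{2a}$ is at finite Hausdorff distance from a subspace $E$. Subadditivity and continuity show that $\psi$ is bounded on $E$. Thus $E\subset W=\{0\}$, and $A_{2a}$ is bounded. Letting $\varepsilon\to0$ in (2) finishes the proof. ∎

**Proposition 10.** *Suppose $V=\mathbb R^d$ and $\int K<\infty$. Then:*

*(a) The occupation measure $\sigma=\int_{\mathbb T}e^{-|t|_1}\delta_{Z(t)}\,dt$ is a.s. absolutely continuous.*

*(b) $U$ is equivalent to Lebesgue measure on $\Sigma^\circ$.*

*(c) $h(x):=\mathbb P(x\in Z(\mathbb T))$ is positive for every $x\in\Sigma^\circ$.*

*(d) $\mathcal R^*\subset\Sigma^\circ$ a.s.*

*Proof.* Direct integration gives $\mathbb E|\widehat\sigma|^2=K$, and (a) follows from Plancherel's theorem. Also $U=\mathbb E\sigma$ has a density $u\in L^2$. Since $\sigma$ is carried by $Z(\mathbb T)$, we have $h>0$ a.e. on $\{u>0\}$.

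The function $u*u$ is continuous, so $S=\{u*u>0\}$ is open. Since $U*U$ is equivalent to $U$, the set $S$ agrees with $\{u>0\}$ up to a null set and is a dense subset of $\Sigma$.

Let $x\in\Sigma^\circ$. As $0\in\overline S$, the open set $x-S$ meets $\Sigma^\circ$, and so it meets $S$. Thus $S\cap(x-S)$ has positive measure and $u*u(x)>0$. This proves $S=\Sigma^\circ$ and (b). The shift property gives $h(x)\ge\int u(y)h(x-y)\,dy>0$, which is (c).

For exponential $\tau$ we have $Z(\tau)\in\Sigma^\circ$ a.s. So the closure of $Z(\tau+\mathbb R_+^N)$ lies a.s. in $\Sigma^\circ+\Sigma\subset\Sigma^\circ$. By Fubini's theorem, a.s. this holds for almost every value of $\tau$. This gives (d). ∎

These propositions prove Theorem 2 when $V=\mathbb R^d$. In general they apply to $Y$ in $V$, whose kernel is comparable to $K|_V$. The case $V=\{0\}$ is trivial for $Y$.

Write $C_j(t)=S_j(\nu_j(t))$, with independent random walks $S_j$ and Poisson processes $\nu_j$. For a multi-index $\mathbf n$ put $S(\mathbf n)=\sum_jS_j(n_j)$. The second condition of Theorem 2 says that $\mathbb P(x-S(\mathbf n)\in\Sigma^\circ)>0$ for some $\mathbf n$.

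Necessity follows by conditioning on the walks, since
$$\mathcal R^*(Z)\subset\bigcup_{\mathbf n}\big(S(\mathbf n)+\mathcal R^*(Y)\big).$$
Conversely, the two conditions give $\mathbb P\big(x-S(\mathbf n)\in Y([\delta,T]^N)\big)>0$ for some $\mathbf n,\delta,T$. The event that $\nu_j=n_j$ throughout $[\delta,T]$ for all $j$ is independent of this one and has positive probability. On their intersection, $Z$ hits $x$. ∎

## 4. Proof of Theorem 3

Until the last step of this section, assume $V=\mathbb R^d$. Let $R$ now be the measure on $\mathbb R^d\times\mathbb R^n$ associated with $(Z,H)$.

**Lemma 11.** *As $\varepsilon\to0$, the measures $\rho_\varepsilon(dz)=\int_{x\in\mathbb R^d} p_\varepsilon(x)R(dx,dz)$ converge weakly to a finite measure $\rho$. Uniformly in $z\in\mathbb R^n$, $r>0$ and $a\ge1$,*
$$\rho(\mathbb B_r)\asymp\kappa(r),\qquad\rho(z+\mathbb B_{ar})\lesssim a^n\kappa(r).$$

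*Proof.* The transforms $\widehat\rho_\varepsilon(\eta)=(2\pi)^{-d}\int\gamma_\varepsilon(\xi)K(\xi,\eta)\,d\xi$ increase as $\varepsilon\downarrow0$. Their limit is lower semicontinuous and is bounded by its finite value at $0$, so it is continuous at $0$. Lévy's continuity theorem gives $\rho$, and
$$\kappa(r)=c_0\int e^{-|z|^2/4r^2}\rho(dz)$$
for a constant $c_0$.

Since $\widehat\rho\ge0$, translating the Gaussian cannot increase this integral. Also $\kappa(ar)\le a^n\kappa(r)$ by definition. These two facts give the upper bounds. Finally,
$$\kappa(r)\le c_0\rho(\mathbb B_{ar})+e^{-3a^2/16}\kappa(2r).$$
For a large fixed $a$ the last term is at most $\kappa(r)/2$. Then $\kappa(ar)\le a^n\kappa(r)\lesssim\rho(\mathbb B_{ar})$, which is the lower bound. ∎

If $H(t)=t$, then $\int e^{-q|t|_1}\rho(dt)=(2\pi)^{-d}J(1+q)$, as one sees by computing with $\rho_\varepsilon$. Lemma 11 therefore gives $\kappa(1/q)\asymp J(1+q)\asymp J(q)$.

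By Proposition 10(a) we can disintegrate the measure $e^{-|t|_1}dt$ on $\mathbb T$ as
$$e^{-|t|_1}dt=\int\ell_x(dt)\,dx,$$
where the finite measure $\ell_x$ is carried by $\{t:Z(t)=x\}$. The next lemma is what yields conclusions almost surely on $\{\Gamma_x\neq\emptyset\}$.

**Lemma 12.** *Almost surely, for a.e. $x$, every open $O\subset\mathbb T$ that meets $\{t:Z(t)=x\}$ satisfies $\ell_x(O)>0$.*

*Proof.* For a bounded box $Q\subset\mathbb R^N$, fix the version
$$L(Q,y)=\limsup_{i\to\infty}|\mathbb B_{1/i}|^{-1}\int_Q\mathbf 1\{|Z(t)-y|\le1/i\}\,dt$$
of the occupation density. It is monotone in $Q$. For $Q\subset\mathbb T$ and a.e. $y$, it is positive exactly when $\ell_y(Q)>0$.

Fix $\delta>0$. Put $w(y)=\mathbb P\big(L([-\delta,\delta]^N,-y)=0\big)$ and $D=[0,\delta]^N$. For $t\in D$ we have $D\subset t+[-\delta,\delta]^N$, so stationarity of increments gives $w(y)\le\mathbb P\big(L(D,Z(t)-y)=0\big)$. Averaging over $t\in D$,
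$$\delta^Nw(y)\le\mathbb E\int L(D,z)\,\mathbf 1\{L(D,z-y)=0\}\,dz\le\mathbb E\,\|L(D,\cdot)-L(D,\cdot-y)\|_1 .$$
By bounded convergence, $w(y)\to0$ as $y\to0$, and $w(0)=0$.

Let $Q$ be a bounded open box with $Q'=Q+[-\delta,\delta]^N\subset\mathbb T$. Put $F(x,\omega)=\mathbf 1\{L(Q',-x)=0\}$. For $t\in Q$, stationarity gives $E_tF\le w(x+Z(t))$.

By Lemma 6(b), a.e. on $\{F=1\}$ the numbers $w(x+Z(t))$, for rational $t\in Q$, are bounded away from $0$. Hence so are the numbers $|x+Z(t)|$. By right continuity, $-x\notin Z(Q)$. Apply this to all rational $Q$ and $\delta$. ∎

Put $\Gamma_x(O)=\{H(t):t\in O,\ Z(t)=x\}$. Call $x$ *good* for a given path if, for every open $O\subset\mathbb T$, the set $\Gamma_x(O)$ is empty or has Hausdorff dimension $\underline\beta$ and packing dimension $\overline\beta$.

**Proposition 13.** *Almost surely, almost every $x$ is good.*

*Proof.* **Upper bounds.** Let $\mathcal R_{T,x}\subset\mathbb R^n$ be the section at $x$ of the closure of $(Z,H)([0,T]^N)$. Put $n_r(x)=r^{-n}|\mathcal R_{T,x}+\mathbb B_r|$. Up to a constant, this bounds the number of balls of radius $2r$ needed to cover the section.

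Apply Lemma 7 with $A=\operatorname{diag}(\varepsilon I_d,rI_n)$ and let $\varepsilon\to0$. This gives
$$\mathbb E\int n_r(x)\,dx\lesssim1/\kappa(r).$$
If $s>\underline\beta$, then $\kappa(r_i)\ge r_i^s$ along some sequence $r_i\to0$. By Fatou's lemma, $\liminf_i r_i^sn_{r_i}(x)<\infty$ for a.e. $(x,\omega)$. Hence $\dim_H\mathcal R_{T,x}\le s$.

If $s>\overline\beta$, then $\sum_i2^{-is}n_{2^{-i}}(x)<\infty$ for a.e. $(x,\omega)$. Hence the upper box dimension of $\mathcal R_{T,x}$, and so its packing dimension, is at most $s$. Now take the union over $T\in\mathbb N$.

**Lower bounds.** We use the usual energy method. Let $\sigma_x$ be the image of $\ell_x$ under $H$, and let $\sigma$ be the occupation measure of $(Z,H)$. The function $x\mapsto\widehat\sigma_x(\eta)$ has Fourier transform $\widehat\sigma(\cdot,\eta)$, and $\mathbb E|\widehat\sigma|^2=K$. Plancherel's theorem gives
$$\mathbb E\iint\sigma_x(z+\mathbb B_r)\,\sigma_x(dz)\,dx\lesssim r^n\,\mathbb E\iint e^{-r^2|\eta|^2}|\widehat\sigma_x(\eta)|^2\,d\eta\,dx\lesssim\kappa(r).$$
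So for a.e. $(x,\omega)$ and $\sigma_x$-a.e. $z$, the following hold.

* If $s<\underline\beta$, summing over dyadic $r$ gives $\limsup_{r\to0}r^{-s}\sigma_x(z+\mathbb B_r)<\infty$.
* If $s<\overline\beta$, Fatou's lemma along a sequence with $\kappa(r_i)\le r_i^s$ gives $\liminf_{r\to0}r^{-s}\sigma_x(z+\mathbb B_r)<\infty$.

By the density theorems for Hausdorff and packing measure [Fa, Ch. 2], every set of positive $\sigma_x$-measure has $\dim_H\ge\underline\beta$ and $\dim_P\ge\overline\beta$. By Lemma 12, every nonempty $\Gamma_x(O)$ is such a set. ∎

**A fixed level.** Fix $x$ and let $\tau$ be exponential. Then $x-Z(\tau)$ has a density and is independent of the shifted process. So it is a.s. good for that process. By Fubini's theorem, a.s. this holds for almost every value of $\tau$, and hence along a sequence $\tau_i\to0$. Since
$$\Gamma_x(O)=\bigcup_i\Gamma_x\big(O\cap(\tau_i+\mathbb T)\big),$$
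the level $x$ is a.s. good.

**General $V$.** Remove from $(Z,H)$ the jumps whose first component lies outside $V$. The remaining process $(Y,H_0)$ takes values in $V\times\mathbb R^n$. Its functions $\kappa$ and $J$ are comparable to the original ones.

Describe the removed jumps by walks and Poisson clocks $\nu_j$ as in Section 3, and condition on the walks. On the box
$$Q_{\mathbf n}=\{t\in\mathbb T:\nu_j(t_j)=n_j\text{ for all }j\},$$
we have $(Z,H)=(Y,H_0)+(y_{\mathbf n},z_{\mathbf n})$ for a constant vector $(y_{\mathbf n},z_{\mathbf n})$. Almost surely, each level $x-y_{\mathbf n}$ that belongs to $V$ is good for $(Y,H_0)$.

It remains to show that if the set $\{t\in\mathbb T:Y(t)=x-y_{\mathbf n}\}$ meets $Q_{\mathbf n}$, then a.s. it meets the interior of $Q_{\mathbf n}$. The nonzero endpoints of the sides of $Q_{\mathbf n}$ have a joint density and are independent of this set. Move all these endpoints outward by a common amount $s\in\mathbb R$. There is at most one $s$ for which the set meets the box but not its interior. By Fubini's theorem, the exceptional endpoints form a null set. This proves Theorem 3. ∎

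## 5. Proof of Theorem 1

If $V=\{0\}$, then $X$ is a step process, $M_k$ is countable and nonempty, $\mathcal T_k$ has interior points, and $U^q(\{0\})\asymp1/q$ for $q\geq1$. All assertions follow. So assume $V\ne\{0\}$.

Write $X=Y+C$. Let $\pi$ be the Lévy measure of $C$, with total mass $\lambda$. Taking Fourier transforms verifies that $U^q=U_Y^{q+\lambda}*(\delta_0+\pi*U^q)$. Hence, for $q\ge1$,
$$U^q|_V=U_Y^{q+\lambda}*m_q,\qquad\text{where } m_q\ge\delta_0\text{ is a measure on $V$ of mass at most }1+\lambda.\tag{3}$$
By (3) and the resolvent equation, if one of the measures $U^q|_V$, $U^q_Y$ with $q\geq1$ has a density, then all do. The same is true of densities in $L^k(V)$.

**Step 1: double points force $U^1|_V$ to be equivalent to Lebesgue measure on $V$.** Suppose $\mathbb P(M_2\ne\emptyset)>0$. Then for some rational $a$, with positive probability, $X(s)=X(t)$ for some $0<s<a<t$.

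The processes $X(a)-X((a-\cdot)-)$ on $[0,a)$ and $X(a+\cdot)-X(a)$ are independent and distributed as $X$. So for the additive process formed from two independent copies of $X$, we have $\mathbb P(0\in\mathcal R^*)>0$.

By Section 3, $U_Y^1*U_Y^1$ is equivalent to Lebesgue measure on $\Sigma^\circ$, and hence so is $U^1_Y$. Moreover $\mathbb P(-C(2)\in\Sigma^\circ)>0$. In particular, $U^1|_V$ is absolutely continuous.

Choose a ball $D\subset V$ about $0$ such that $\mathbb P(D-C(2)\subset\Sigma^\circ)>0$. The laws of $C(t)$, $t>0$, are mutually equivalent. So $U^1$ is equivalent to the convolution of $U_Y^1$ with the law of $C(2)$. It therefore charges every subset of $D$ of positive Lebesgue measure.

Since $U^1$ is equivalent to its convolution powers, the same holds with $nD$ in place of $D$, for every $n$. This proves Step 1.

Each of conditions 1–3 thus implies that $U^1|_V$ has an a.e. positive density $u$. We assume this from now on.

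**Step 2: independent copies.** Let $v^q$ be the density of $U_Y^q$, and put $\bar v^q(z)=\frac12(v^q(z)+v^q(-z))$. Form $(Z,H)$ as in (1) from $k$ independent copies of $Y$. The active subspace of $Z$ is all of $V^{k-1}$.

The measure $R$ is the law of $((\zeta_j-\zeta_k)_{j<k},\zeta_k)$, where the $\zeta_j$ are independent with density $\bar v^1$. Therefore
$$\rho_\varepsilon(dz)=(p_\varepsilon*\bar v^1)(z)^{k-1}\,\bar v^1(z)\,dz .$$
By Fatou's lemma and Hölder's inequality, its total mass tends to $\int(\bar v^1)^k$, finite or not. That mass also tends to a constant times $\int K(\xi,0)\,d\xi$. Thus
$$\int K(\xi,0)\,d\xi<\infty\iff u\in L^k(V),\tag{4}$$
and in that case $\rho(dz)=\bar v^1(z)^k\,dz$.

Assume $u\in L^k(V)$, and apply the same computation to $Y(t/q)$, whose potential density is $qv^q$. It shows that $J(q)$ is a constant multiple of $\int(\bar v^q)^k$. For the fixed value $q=1+\lambda$ the kernel is comparable to $K$, so Lemma 11 gives
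$$\int_{\mathbb B_r}(v^{1+\lambda})^k\asymp\kappa(r),\qquad\sup_z\int_{z+\mathbb B_r}(v^{1+\lambda})^k\lesssim\kappa(r).$$
Now (3) and Minkowski's inequality yield
$$\int_{V\cap\mathbb B_r}u^k\asymp\kappa(r),\qquad\int_V(u^q)^k\asymp J(q+\lambda).$$
So the dimensions claimed for $M_k$ are the indices of Theorem 3 for this $H$. Those claimed for $\mathcal T_k$ are the indices for $H(t)=t$. Below, "good" refers to both choices of $H$.

**Step 3: necessity and upper bounds.** Fix $c\in V^{k-1}$ and consider the equations
$$Y(t_j)-Y(t_k)=c_j\quad(j<k),\qquad0<t_1<\dots<t_k.\tag{5}$$
Fix $h>0$. Let $e_1,\dots,e_k$ be independent standard exponential variables, independent of $X$. Put $a_1=e_1$ and $a_{j+1}=a_j+h+e_{j+1}$.

The pieces $Y_j(s)=Y(a_j+s)-Y(a_j)$, $0\le s\le h$, are independent copies of $Y$ on $[0,h]$. The gaps $G_j=Y(a_{j+1})-Y(a_j+h)$ have law $U_Y^1$ and are independent of each other and of the pieces.

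Form $Z$ from the pieces. For $t=a+s$ with $s\in(0,h)^k$, the equations (5) read
$$Z(s)=x,\qquad x_j=c_j+\sum_{i=j}^{k-1}\big(Y_i(h)+G_i\big).\tag{6}$$
Given the pieces, $x$ has a density on $V^{k-1}$.

* If $u\notin L^k$, then by (4) and Theorem 2 the set $Z((0,h)^k)$ is a.s. Lebesgue null. So (6) a.s. has no solution.
* If $u\in L^k$, then $x$ is a.s. good by Proposition 13. So the solution set in $a+(0,h)^k$, and its image under $t\mapsto Y(t_k)$, have at most the claimed dimensions.

By Fubini's theorem, a.s. these conclusions hold for all rational $h$ and almost every admissible $a$. Countably many of the corresponding boxes cover $\{0<t_1<\dots<t_k\}$. So the conclusions hold for the whole solution set of (5).

Now condition on $C$. Every $t\in\mathcal T_k$ solves (5) with $c_j=C(t_k)-C(t_j)$, and $C$ takes only countably many values. This proves that 1 implies 3, and it proves all the upper bounds.

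**Step 4: sufficiency and lower bounds.** Assume 3. Use the same pieces, and restrict to the event that $C$ has no jump in any interval $[a_j,a_j+h]$.

On this event, $a+s\in\mathcal T_k$ is equivalent to (6) with $c=0$ and with $G_j$ replaced by $X(a_{j+1})-X(a_j+h)$. These new gaps have law $U^1$. The event, the pieces and the new gaps are independent.

Given the pieces, the law of $x$ restricted to $V^{k-1}$ is therefore equivalent to Lebesgue measure. By Proposition 10(a), $Z((0,h)^k)$ has positive Lebesgue measure a.s. So with positive probability $x$ lies in this set and is good.

Hence, for some $T$, with positive probability the multiple times and multiple points of $X|_{[0,T]}$ form nonempty sets of at least the claimed dimensions. The increments of $X$ on the intervals $[iT,(i+1)T]$ are independent and identically distributed, so a.s. this happens on one of them. This proves 2 and the lower bounds. Since 2 implies 1, the proof is complete. ∎

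## 6. Proof of Corollary 5

**Densities.** The eigenvalues of $B$ have positive real parts [MS, Ch. 7], and $\Psi(c^{B^*}\xi)=c\Psi(\xi)$.

If $\operatorname{Re}\Psi$ had a nonzero root, it would have roots accumulating at $0$. The closed group of roots would then contain a line, contradicting fullness. Scaling now gives $\operatorname{Re}\Psi(\xi)\gtrsim|\xi|^b$ for $|\xi|\ge1$, for some $b>0$.

Hence $V=\mathbb R^d$, and $X(t)$ has a density $f_t(x)$ that is jointly continuous for $t>0$. For $t\in[1,c]$, all orthogonal projections of $X(t)$ have densities bounded by a common constant. By scaling, $\|f_t\|_\infty\lesssim t^{-\operatorname{tr}B}$ for all $t>0$.

**Existence.** We have $\|f_t\|_k\le\|f_t\|_\infty^{1-1/k}\lesssim t^{\theta/k-1}$. So $\theta>0$ implies $u\in L^k$.

Conversely, if $u\in L^k$, then $\|u^q\|_k\to0$ as $q\to\infty$, by dominated convergence. Scaling gives $\|u^q\|_k^k=q^{-\theta}\|u\|_k^k$ for $q=c^n$, so $\theta>0$.

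Next, $u*u$ is lower semicontinuous, hence positive on some nonempty open set $O$. If $U^1(A)=0$, then $(U^1)^{*3}(A)=0$, so $|A\cap(y+O)|=0$ for $U^1$-a.e. $y$. When $U^1$ has full support this forces $|A|=0$. Thus $u>0$ a.e. exactly when $\operatorname{supp}U^1=\mathbb R^d$. Theorem 1 now gives the criterion.

**Dimension.** Assume that the criterion holds. Put $\varphi(y)=\theta y+\sum_i(1-y/\alpha_i)_+$ and $\Delta=\min_{y\geq0}\varphi(y)$. By Theorem 1, it suffices to show that $\int_{\mathbb B_r}u^k=r^{\Delta+o(1)}$.

As $t\to0$, the singular values of $t^B$ are $t^{1/\alpha_i+o(1)}$. Using the bound on projections, we get for small $\delta>0$ and $t\le1$
$$\int_{\mathbb B_r}f_t^k\lesssim t^{\theta-k}\,\mathbb P(|X(t)|\le r)\lesssim_\delta t^{\theta-k-\delta}\prod_i\min(1,rt^{-1/\alpha_i})\le t^{\delta-k}r^{\Delta_\delta}.$$
Here $\Delta_\delta=\min_{y\geq0}(\varphi(y)-2\delta y)$, and the last step follows by writing $t=r^y$. For $t\ge1$ the integral is $\lesssim r^d$, and $d=\varphi(0)\ge\Delta$. Since $\Delta_\delta\to\Delta$ as $\delta\to0$, Minkowski's inequality gives $\int_{\mathbb B_r}u^k\le r^{\Delta-o(1)}$.

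For the lower bound, note that
$$\int_0^\infty te^{-t}f_t(0)\,dt=\int u(x)u(-x)\,dx>0.$$
So $f$ is bounded below by a positive constant on some set $[s_1,s_2]\times\mathbb B_\eta$. For $t=c^{-n}$, scaling gives $u\gtrsim t^{1-\operatorname{tr}B}$ on $t^B\mathbb B_\eta$. Therefore
$$\int_{\mathbb B_r}u^k\gtrsim t^{k(1-\operatorname{tr}B)}\,|\mathbb B_r\cap t^B\mathbb B_\eta|\gtrsim_\delta t^{\theta+\delta}\prod_i\min(1,rt^{-1/\alpha_i}).$$
Choose $t\asymp r^y$, where $y$ minimizes $\varphi$, and let $\delta\to0$. This gives $\int_{\mathbb B_r}u^k\ge r^{\Delta+o(1)}$. ∎
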